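# Stable rank one bounds the exponential rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every unital C\*-algebra of stable rank one, products of two exponentials are dense in the identity component of the unitary group. If the algebra is also simple, single exponentials are dense. Both numbers are optimal. The proof rests on a Weyl-type formula, in terms of Cuntz classes, for the distance between orbits of periodic operators.

## 1. Introduction

Let $A$ be a unital C\*-algebra. Every element of the identity component $U_0(A)$ of its unitary group is a finite product of exponentials $e^{ih}$ with $h=h^*$. The *exponential rank* of Phillips and Ringrose [PR] measures how many are needed; see [P2] for a survey. One writes $\operatorname{cer}(A)\le n$ if $n$ always suffice, and $\operatorname{cer}(A)\le n+\varepsilon$ if products of $n$ exponentials are dense in $U_0(A)$. The latter implies $\operatorname{cer}(A)\le n+1$.

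Phillips [P1] showed that the exponential rank can be arbitrarily large. Lin [L1] showed that real rank zero forces $\operatorname{cer}(A)\le1+\varepsilon$. We settle the corresponding problem for stable rank one, that is, for algebras whose invertible elements are dense. To our knowledge, even finiteness of the exponential rank was open for this class, and for its simple members.

The best earlier results that we know require additional structure.

- Lin [L2] proved the bound $1+\varepsilon$ for separable simple $\mathcal Z$-stable algebras of rational tracial rank at most one.
- Elliott, Li and Niu [ELN, §11] obtained $1+\varepsilon$ for a large class of reduced free products. Their method applies to separable simple exact algebras with stable rank one, strict comparison and a unique trace.
- For one-dimensional noncommutative CW complexes, Gong, Lin and Niu proved the bound $3+\varepsilon$ [GLN, Theorem 3.16]. The bound $2+\varepsilon$ for these algebras is stated in [GL, Proposition 10.4].

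**Theorem A.** *If $A$ is a unital C\*-algebra of stable rank one, then $\operatorname{cer}(A)\le2+\varepsilon$. More precisely, the products $e^{ih_1}e^{ih_2}$ with $h_1,h_2$ self-adjoint and $\|h_2\|<\pi$ are dense in $U_0(A)$.*

**Theorem B.** *If $A$ is a simple unital C\*-algebra of stable rank one, then $\operatorname{cer}(A)\le1+\varepsilon$.*

Theorem B is sharp because $\operatorname{cer}(\mathcal Z)=1+\varepsilon$ [L2]. Section 6 shows that one exponential does not suffice in Theorem A. We do not decide whether $2+\varepsilon$ can be replaced by the exact bound $2$.

No nuclearity, exactness or comparison is assumed. Theorem B covers Villadsen's algebras with perforation [V] as well as $C_r^*(F_n)$ [DHR]. It also gives $\operatorname{cer}\le1+\varepsilon$ for every simple unital $\mathcal Z$-stable algebra. Indeed, such an algebra has stable rank one or is purely infinite [GJS, Rø], and the second case is due to Phillips [P3].

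**Method.** Jacelon, Strung and Toms [JST] compute the distance between unitary orbits of self-adjoint elements by replacing the elements with models that have the same Cuntz classes and obey Weyl's eigenvalue-matching formula. We prove an analogue of their distance formula and apply it to unitaries.

The Cuntz classes of functions of a unitary miss its determinant. We therefore write the unitary as the holonomy of an operator $\frac1{2\pi i}\frac d{dx}+k(x)$ on the circle, and use renormalised Cuntz classes of the spectral subspaces of that operator. Sections 2–4 prove a Weyl formula for these data. Section 5 constructs models with constant $k$, whose holonomies are exponentials.

As a by-product we obtain the formula of [JST] under the sole hypothesis of stable rank one. For positive $a,b$, let $d_U(a,b)$ be the distance between their unitary orbits. Let $d_W(a,b)$ be the infimum of the $r>0$ such that $(a-t-r)_+\precsim(b-t)_+$ and $(b-t-r)_+\precsim(a-t)_+$ for all $t>0$.

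**Corollary C.** *In every C\*-algebra of stable rank one, $d_U=d_W$.*

The earlier general estimates were $d_W\le d_U\le8d_W$ [CE] and $d_U\le4d_W$ [RS].

Stable rank one and simplicity are separably inheritable [B, II.8.5]. We may therefore assume, from now on, that **$A$ is separable, unital and of stable rank one**.

## 2. Cuntz classes and profiles

We view the Cuntz semigroup $\mathrm{Cu}(A)$ as classes of countably generated Hilbert $A$-modules. Write $\ll$ for its way-below relation and $e=[1_A]$. We use the following published facts.

**(C1)** Increasing sequences have suprema, and every element is the supremum of a $\ll$-increasing sequence. Addition preserves these suprema, and $x'\ll x$, $y'\ll y$ imply $x'+y'\ll x+y$ [CEI].

**(C2)** If $x'\ll x\le y$, there is $w$ with $x'+w\le y\le x+w$ [RW, Lemma 7.1].

**(C3)** $[E]\le[F]$ if and only if $E$ is isomorphic, as a Hilbert module, to a closed submodule of $F$ [CEI, Theorem 3].

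**(C4)** If $x+z\ll y+z$, then $x\ll y$. If $x+e\le y+e$, then $x\le y$ [RW, Theorem 4.3; APRT, §2].

**(C5)** Finite infima exist, and $(x\wedge y)+z=(x+z)\wedge(y+z)$ [APRT, §3].

By (C1), $\wedge$ also preserves suprema of increasing sequences. Suppose that finitely many relations $x_i\ll\Phi_i(y)$ hold, where each $\Phi_i$ is built from $+$, $\wedge$ and constants. Then they all persist when $y$ is replaced by a sufficiently large $y'\ll y$. We use this without further comment.

**Lemma 2.1.** *Suppose $x'\ll x\le Rz$ in $\mathrm{Cu}(A)$, with $R\in\mathbb N$. There are $y',y$ with $x'\le y'\ll y\le x$ and $y\le y'+z$.*

*Proof.* For $R=1$ take $y'=x'$ and $y=x$. Suppose the result holds for $R$, and let $x\le(R+1)z$. Choose $x'\ll x''\ll x$ and put $w=x\wedge Rz$. By (C5), $x\le w+z$, so $x''\le w'+z$ for some $w'\ll w$.

By induction there are $v',v$ with $w'\le v'\ll v\le w$ and $v\le v'+z$. The element $y=x\wedge(v'+z)$ dominates $x''$ and $v$. Choose $y'\ll y$ dominating $x'$ and $v'$. Then $y\le v'+z\le y'+z$. ∎

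Let $\Gamma\supset\mathrm{Cu}(A)$ consist of the formal differences $x-me$, with $x\in\mathrm{Cu}(A)$ and $m\ge0$. This is Robert's augmented Cuntz semigroup [Ro]. Adding $e$ preserves and reflects $\le$ and $\ll$, and commutes with $\wedge$. So these notions extend to $\Gamma$, and any finite computation in $\Gamma$ can be translated into $\mathrm{Cu}(A)$.

A *profile* is a map $N:\mathbb R\to\Gamma$ such that
$$N(s)\ll N(t)\quad(s<t),\qquad N(t+1)=N(t)+e.$$
Each value of a profile is bounded by a multiple of $e$. Define a pseudometric by
$$d(N,N')=\inf\{r>0: N(t)\le N'(t+r)\text{ and }N'(t)\le N(t+r)\text{ for all }t\}.$$

The next lemma is a version of McShane's Lipschitz extension theorem. The difficulty is that infima need not preserve $\ll$.

**Lemma 2.2.** *Let $(Z,\sigma)$ be a finite metric space. Suppose profiles $N_z$ are given on a nonempty subset of $Z$, with $d(N_z,N_{z'})<\sigma(z,z')$ for $z\ne z'$. Then the family extends to $Z$ with the same property.*

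*Proof.* We add one point at a time. Given finitely many profiles with $d(N_i,N_j)<r_i+r_j$ for all $i,j$, it suffices to find $N$ with $d(N,N_j)<r_j$ for all $j$.

Choose $\eta=1/K$ so small that the numbers $s_j=r_j-3\eta$ still satisfy $d(N_i,N_j)<s_i+s_j$. Put
$$w_l=\bigwedge_jN_j(l\eta+s_j).$$
The sequence $(w_l)$ increases, $w_K=w_0+e$, and $N_j(l\eta-s_j)\le w_l$. For $1\le l\le K$ choose $x_l\ll w_l$ with $N_j((l-1)\eta-s_j)\ll x_l$ for all $j$.

Since $x_l\ll w_0+e$, Lemma 2.1 with $z=e$ gives $y_0\ll y\le w_0$ such that $y_0+e$ dominates $y$ and every $x_l$. The elements $w'_l=w_l\wedge(y_0+e)$ increase with $l$, and $w_l'$ dominates $y$ and $x_l$. We can therefore choose $y_l\ll w_l'$ successively, for $1\le l<K$, such that
$$y_{l-1}\ll y_l,\qquad N_j((l-1)\eta-s_j)\le y_l\le w_l\quad\text{for all }j.$$
These relations also hold for $y_K=y_0+e$.

Set $N(l\eta)=y_l$. If $y_{l-1}\ll y_l=[a]$ (after translation), interpolate between them by the classes $[(a-s)_+]$ for small $s>0$. Extend periodically. This gives a profile with $d(N,N_j)\le s_j+2\eta<r_j$. ∎

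## 3. A Weyl formula for periodic flags

### Submodules

For closed submodules $E,F$ of a Hilbert module, write $E\Subset F$ if some positive adjointable contraction has range in $F$ and fixes $E$ pointwise. For $F\subset A^n$, regard $\mathcal K(F)$ as a hereditary subalgebra of $M_n(A)$. It has stable rank one.

Suppose $p_0$ witnesses $E\Subset F\subset A^n$. Let $b$ be a strictly positive contraction in $\mathcal K(F)$. Then $p=p_0+(1-p_0)^{1/2}b(1-p_0)^{1/2}$ is another witness, and $\overline{pA^n}=F$. The modules $F_s=\overline{(p-s)_+A^n}$ satisfy
$$E\Subset F_s\Subset F_{s'}\Subset F\quad(0<s'<s<1),\qquad \sup_s[F_s]=[F].\tag{3.1}$$
In particular $[E]\ll[F]$.

Part (a) below is a form of Pedersen's unitary extension theorem [Pe].

**Lemma 3.1.** *Let $F\subset A^n$ be a closed submodule, and let all modules below be closed submodules of $F$.*

(a) *If $G_0\Subset G$ and $\phi:G\to F$ is an embedding of Hilbert modules, some unitary in $1+\mathcal K(F)$ agrees with $\phi$ on $G_0$.*

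(b) *If $E\Subset E'$ and $[E']\le y\le[F]$, there is $G$ with $E\Subset G$ and $[G]=y$.*

(c) *Suppose $E\Subset E'\subset G_0\Subset G$, $E'\subset G'$ and $[G]\le[G']$. Then some unitary in $1+\mathcal K(F)$ fixes $E$ pointwise and maps $G_0$ into $G'$.*

*Proof.* (a) Let $p$ witness $G_0\Subset G$. Then $x=\phi p\in\mathcal K(F)$ and $x^*x=p^2$. Adjoin a new unit to $\mathcal K(F)$. Choose an invertible $y$ with positive scalar part and $\|y-x^*\|<1$; to do so, approximate $x^*+\frac12$ by an invertible and correct the phase. The matrix
$$\begin{pmatrix}x&(1-xx^*)^{1/2}\\(1-x^*x)^{1/2}&-y\end{pmatrix}$$
is at distance less than $1$ from a unitary. Hence its Schur complement
$$z=x+(1-xx^*)^{1/2}y^{-1}(1-x^*x)^{1/2}$$
is invertible, with positive scalar part. For $\xi\in G_0$ we have $z\xi=x\xi=\phi\xi$ and $z^*z\xi=\xi$. So $z|z|^{-1}$ is the required unitary.

(b) By (C3), choose $G_1\subset F$ of class $y$ and an embedding $\phi:E'\to G_1$. Choose $E\Subset E''\Subset E'$. By (a), some unitary $v\in1+\mathcal K(F)$ agrees with $\phi$ on $E''$. Take $G=v^*G_1$.

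(c) Choose an embedding $\phi:G\to G'$. By (a), applied inside $G'$, some unitary $v_1\in1+\mathcal K(G')$ agrees with $\phi$ on $E$. Apply (a) to $v_1^*\phi$. ∎

### Flags

The following language comes from the theory of loop groups [PS]. Let $\mathcal H=\ell^2(\mathbb Z,A)$, let $S$ be the right shift, and let $\mathcal H_m$ consist of the sequences supported in $(-\infty,m]$.

A *lattice* is a closed submodule $X$ with $\mathcal H_{-m}\subset X\subset\mathcal H_m$ for some $m$. Write $X=\mathcal H_{-m}\oplus X^m$ with $X^m\subset A^{2m}$, and put
$$[X]=[X^m]-me\in\Gamma.$$
This is independent of $m$, and $[SX]=[X]+e$. Taking $m$ large, we can apply (3.1) and Lemma 3.1 to lattices.

A *flag* is a family of lattices $L(t)$, $t\in\mathbb R$, with
$$L(s)\Subset L(t)\quad(s<t),\qquad L(t+1)=SL(t).$$
Its classes form a profile $[L]$. Define
$$\rho(L,M)=\inf\{r>0:L(t)\subset M(t+r)\text{ and }M(t)\subset L(t+r)\text{ for all }t\}.$$

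Unitary Laurent polynomials in $S$ with coefficients in $A$ act on lattices and on flags. Let $\mathcal G$ be the group of those that preserve the class of every lattice. Then
$$\bar\rho(L,M)=\inf_{W\in\mathcal G}\rho(L,WM)$$
is a pseudometric, and $d([L],[M])\le\bar\rho(L,M)\le\rho(L,M)$.

Fix $\delta=10^{-4}$. Two flags are *connected* if a finite chain of flags joins them, with consecutive $\rho$-distances less than $\delta$.

**Theorem 3.2.** *If $L$ and $M$ are connected, then $\bar\rho(L,M)=d([L],[M])$.*

The proof is a covering-space argument. We prove local uniqueness, then lift paths of profiles, and finally contract loops using Lemma 2.2.

### Local uniqueness

For a finitely supported matrix $c$ over $A$, define the Laurent polynomial $\operatorname{Per}(c)=\sum_{n\in\mathbb Z}S^ncS^{-n}$.

Let $E\subset F\subset SE$ be lattices. Let $v=1+c$ be a unitary fixing $E$ pointwise, where $c$ is a finite matrix and $c,c^*$ have range in $F$. The operators $c_n=S^ncS^{-n}$ are mutually orthogonal, because $c_n$ and $c_n^*$ vanish on $S^nE\supset S^{n'}F$ for $n'<n$. So $W=1+\operatorname{Per}(c)$ is unitary. We call it the *periodisation* of $v$.

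Let $X$ be a lattice with $S^{-m}E\subset X\subset S^mF$. For $n>m$, the operators $c_n$ vanish on $X$. For $n<-m$, they and their adjoints have range in $X$. Hence
$$WX=\prod_{|n|\le m}(1+c_n)\,X.$$
It follows that $W\in\mathcal G$, and that $WX=vX$ whenever $E\subset X\subset F$.

The next lemma is a relative version of the uniqueness theorem of Ciuperca and Elliott [CE].

**Lemma 3.3.** *Let $d([L],[M])<\epsilon$ and $a<b$. Suppose there are lattices with*
$$E\Subset E'\subset L(a)\cap M(a),\qquad L(b),M(b)\subset F\subset SE.$$
*Then there is $W\in\mathcal G$ with $WE=E$ such that, for $a\le t\le b-9\epsilon$,*
$$L(t)\subset WM(t+9\epsilon),\qquad WM(t)\subset L(t+9\epsilon).$$

*Proof.* Put $t_j=a+3j\epsilon$. Let $X_j$ denote $L$ for even $j$ and $M$ for odd $j$. We move $M$ repeatedly by periodisations. Step $j$, performed as long as $t_{j+1}\le b$, achieves
$$X_j(t_j+\epsilon)\subset X_{j+1}(t_{j+1})$$
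and retains $X_i(t_i)\subset X_{i+1}(t_{i+1})$ for $i<j$.

For this, apply Lemma 3.1(c) inside $F$ with
$$G_0=X_j(t_j+\epsilon),\qquad G=X_j(t_j+2\epsilon),\qquad G'=X_{j+1}(t_{j+1}).$$
The lower pair is $E\Subset E'$ when $j=0$. When $j>0$ it is $X_{j-1}(t_{j-1})\Subset X_{j-1}(t_{j-1}+\epsilon)$. This pair lies in $G_0$ by the preceding step, and in $G'$ because $X_{j-1}=X_{j+1}$.

Let $v$ be the resulting unitary. Move $M$ by the periodisation of $v$ if $j$ is odd, and of $v^*$ if $j$ is even. The lattices $M(t)$, $a\le t\le b$, stay between $E$ and $F$. The earlier inclusions persist because $v$ fixes $X_{j-1}(t_{j-1})$ pointwise.

Finally, for $a\le t\le b-9\epsilon$, the interval $[t,t+6\epsilon]$ contains a point $t_j$ of each parity. This gives both inclusions. ∎

**Lemma 3.4.** *If $\bar\rho(L,M)<1/10$, then $\bar\rho(L,M)\le30\,d([L],[M])$.*

*Proof.* We may assume $\rho(L,M)<1/10$ and $d([L],[M])<\epsilon<1/100$. It suffices to show $\bar\rho(L,M)\le30\epsilon$.

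First move $M$ by Lemma 3.3, with $[a,b]=[0,\frac12]$, $E=L(-\frac15)$, $E'=L(-\frac1{10})$ and $F=SE$. The resulting inclusions allow a second application, with
$$a=\tfrac14+10\epsilon,\quad b=\tfrac54-10\epsilon,\quad E=L(\tfrac14),\quad E'=L(\tfrac14+\epsilon),\quad F=SE.$$
After this second move we still have $M(b-1)\subset L(\frac14)\subset M(a)$.

Every interval $[t,t+30\epsilon]$ contains either an integer translate of $[b-1,a]$, or an interval of length $9\epsilon$ lying in an integer translate of $[a,b]$. In both cases $L(t)\subset M(t+30\epsilon)$ and $M(t)\subset L(t+30\epsilon)$. ∎

### Lifting

The sharp constant comes from building interlacing rows of lattices, as in a Gelfand–Tsetlin pattern.

**Lemma 3.5.** *Let $L$ be a flag, $N$ a profile with $d([L],N)<r$, and $\epsilon>0$. There is a flag $L'$, connected to $L$, with $\rho(L,L')<r$ and $d([L'],N)<\epsilon$.*

*Proof.* Choose $\eta=1/(2K)$, an integer $m\ge1$, and $0<\gamma<\eta$ such that
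$$3\eta<\min(\epsilon,\delta),\qquad d([L],N)<m(\eta-\gamma),\qquad(m+2)\eta<r.$$
Lemma 2.2 gives profiles $N_0=[L],N_1,\dots,N_m=N$ with $d(N_j,N_{j+1})<\eta-\gamma$.

For $t\in T_j=(j+2\mathbb Z)\eta$ we construct shift-periodic families of lattices such that
$$L_j(t)\Subset L_j^+(t)\subset L_j(t+2\eta),\qquad N_j(t)\le[L_j(t)],\qquad[L_j^+(t)]=N_j(t+\gamma).$$
Start with $L_0=L$ and $L_0^+(t)=L(t+\gamma)$. Given row $j$ and $t\in T_{j+1}\cap[0,1)$, we have
$$[L_j^+(t-\eta)]\le N_{j+1}(t+\gamma)\le[L_j(t+\eta)].$$
Lemma 3.1(b), followed by (3.1), gives lattices with the required classes and
$$L_j(t-\eta)\subset L_{j+1}(t)\Subset L_{j+1}^+(t)\subset L_j(t+\eta).\tag{3.2}$$
Extend them periodically. Then $L_{j+1}^+(t)\subset L_j(t+\eta)\subset L_{j+1}(t+2\eta)$, which completes the induction.

Use (3.1) to interpolate each row $j\ge1$ to a flag. By (3.2), $\rho(L_j,L_{j+1})\le3\eta$. Iterating (3.2) on the grids, and rounding only once, gives $\rho(L_0,L_m)\le(m+2)\eta$. Also $d([L_m],N)\le2\eta+\gamma$. Take $L'=L_m$. ∎

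### Proof of Theorem 3.2

Suppose first that $d([L],[M])<\delta$. We claim that $\bar\rho(L,M)<1/10$.

Let $L=L_0,\dots,L_n=M$ be a connecting chain. Give $\{0,\dots,n\}^2$ the maximum metric multiplied by $2\delta$. Assign the profile $[L_k]$ to $(k,0)$ for $0<k<n$, and $[L]$ to all other boundary points. For $0<k<n$ we have $d([L_k],[L])<2\delta\min(k,n-k)$, so Lemma 2.2 applies. It extends the assignment to profiles $N_{k,j}$ with adjacent distances less than $2\delta$.

We construct rows of flags $L_{k,j}$ satisfying
$$L_{0,j}=L,\quad L_{n,j}=M,\quad d([L_{k,j}],N_{k,j})<\delta,\quad\bar\rho(L_{k,j},L_{k+1,j})<\tfrac1{10}.$$
Row $0$ is the given chain. In any such row, adjacent flags have profiles within $4\delta$, so Lemma 3.4 improves the last bound to $120\delta$.

Given row $j$ and $0<k<n$, Lemma 3.5 supplies $L_{k,j+1}$ with $d([L_{k,j+1}],N_{k,j+1})<\delta$ and $\rho(L_{k,j},L_{k,j+1})<3\delta$. Adjacent flags of the new row have $\bar\rho$-distance at most $126\delta<1/10$, as required.

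In the last row, every profile is within $\delta$ of $[L]$. If $\bar\rho(L,L_{k,n})\le30\delta$, then $\bar\rho(L,L_{k+1,n})\le150\delta<1/10$, and Lemma 3.4 improves this to $30\delta$. Induction on $k$ proves the claim.

In general, let $r>d([L],[M])$ and $0<\epsilon<\delta$. Apply Lemma 3.5 with $N=[M]$. The resulting flag $L'$ is connected to $M$, so the claim and Lemma 3.4 give $\bar\rho(L',M)\le30\epsilon$. Hence $\bar\rho(L,M)<r+30\epsilon$. ∎

## 4. From flags to unitaries

Represent $A$ faithfully and unitally on a Hilbert space $\mathfrak h$. Adjointable operators on $\mathcal H$ then act faithfully on $\ell^2(\mathbb Z,\mathfrak h)=L^2(\mathbb T,\mathfrak h)$, where $\mathbb T=\mathbb R/\mathbb Z$ and $S=e^{2\pi ix}$. Put
$$\mathcal A=C(\mathbb T,A),\qquad\partial=\frac1{2\pi i}\frac d{dx}.$$

A *connection* is an operator $D=\partial+k$ with $k=k^*\in\mathcal A$. It satisfies $SDS^*=D-1$. As a bounded perturbation of $\partial$, it is regular and self-adjoint on $\mathcal H$, so its bounded continuous functions are adjointable. Spectral projections are taken on $L^2(\mathbb T,\mathfrak h)$.

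By the Dyson series, $e^{isD}e^{-is\partial}$ is a norm-continuous path of unitaries in $\mathcal A$. In particular $e^{2\pi iD}\in\mathcal A$. Its value at $x=0$ is the *holonomy* $\operatorname{hol}(D)$. Explicitly, $\operatorname{hol}(D)=v(1)$, where $v'=2\pi i\,vk$ and $v(0)=1$. We record four facts.

- Every $u\in U_0(A)$ is a holonomy. Take for $v$ a smooth unitary path from $1$ to $u$ that is constant near its ends.
- For constant $h$, $\operatorname{hol}(\partial+h)=e^{2\pi ih}$.
- For a unitary $W\in C^1(\mathbb T,A)$, the operator $WDW^*$ is a connection with holonomy $W(0)\operatorname{hol}(D)W(0)^*$.
- By Duhamel's formula, the holonomies along the segment from $D$ to $D'$ form a path of length at most $2\pi\|D-D'\|$.

Let $\chi_D(t)=1_{(-\infty,t)}(D)$. Let $\rho(D,D')$ be the infimum of the $r>0$ such that $\chi_D(t)\le\chi_{D'}(t+r)$ and $\chi_{D'}(t)\le\chi_D(t+r)$ for all $t$. Call $D$ *tame* if $\rho(D,\partial)<\infty$. In that case $f(D)$ is a finite matrix over $A$ for every $f\in C_c(\mathbb R)$.

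Put $g_t(s)=\min\{(t-s)_+,1\}$ and $L_D(t)=\overline{g_t(D)\mathcal H}$. By functional calculus, for $t'<t''$,
$$L_D(t)\subset L_{D'}(t')\ \Longrightarrow\ \chi_D(t)\le\chi_{D'}(t')\ \Longrightarrow\ L_D(t)\Subset L_{D'}(t'').$$
So $D$ is tame exactly when $L_D$ is a flag. For tame $D,D'$ we have
$$\|D-D'\|\le\rho(D,D')=\rho(L_D,L_{D'}).\tag{4.1}$$
To see the inequality, take a finitely supported unit vector. Its spectral measures for $D$ and $D'$ have compact support, and for $r>\rho(D,D')$ their distribution functions are interleaved by a shift of $r$. Their means therefore differ by at most $r$.

Call $D$ *admissible* if it is tame and $L_D$ is connected to $L_\partial$. Write $N_D=[L_D]$.

**Proposition 4.1.** *Let $D,D'$ be admissible, with $d(N_D,N_{D'})<r$. Then a unitary path of length less than $2\pi r$ joins $\operatorname{hol}(D)$ to a unitary conjugate of $\operatorname{hol}(D')$.*

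*Proof.* Theorem 3.2 gives $W\in\mathcal G$ with $\rho(L_D,WL_{D'})<r$. Since $WL_{D'}=L_{WD'W^*}$, inequality (4.1) gives $\|D-WD'W^*\|<r$. ∎

**Proposition 4.2.** *Unitary conjugates of holonomies of admissible connections are dense in $U_0(A)$.*

*Proof.* All implied constants below are absolute.

*Claim.* Let $D$ be tame, and let $k=k^*\in\mathcal A$ have norm below a suitable absolute constant. There are $y=y^*\in C^1(\mathbb T,A)$ and a tame $D'$, with $L_{D'}$ connected to $L_D$, such that
$$\|e^{-iy}(D+k)e^{iy}-D'\|=O(\|k\|^2).$$

Fix $\theta=1/K$ with $7\theta<\delta$. Fix a real Schwartz function $\varphi$ with integral $1$ and Fourier transform supported in $[-\theta,\theta]$.

The automorphisms $\beta_s=\operatorname{Ad}e^{isD}$ form a point-norm continuous flow on $\mathcal A$. Its generator $i[D,\cdot]$ is a bounded perturbation of $i[\partial,\cdot]$, so it has domain $C^1(\mathbb T,A)$. Put
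$$k_1=\int\varphi(s)\beta_s(k)\,ds,\qquad y=\int\varphi(s)\int_0^s\beta_\tau(k)\,d\tau\,ds.$$
Both elements are self-adjoint and of norm $O(\|k\|)$. Moreover $y\in C^1(\mathbb T,A)$ and $i[D,y]=k_1-k$. From
$$e^{-iy}De^{iy}-D=\int_0^1e^{-i\tau y}\,i[D,y]\,e^{i\tau y}\,d\tau$$
we obtain
$$e^{-iy}(D+k)e^{iy}=D+k_1+O(\|k\|^2).\tag{4.2}$$

By the support condition on $\hat\varphi$, the operator $k_1$ maps the spectral subspace of $D$ for a closed interval $I$ into the one for $I+[-\theta,\theta]$; see [Ar]. Put
$$\psi_l(t)=(1-|t/\theta-l|)_+,\qquad c_l=\tfrac12\bigl(\psi_l(D)k_1+k_1\psi_l(D)\bigr).$$
For $1\le l\le K$, fix a smooth $f_l:\mathbb R\to[0,1]$ supported in $I_l=((l-3)\theta,(l+3)\theta)$ and equal to $1$ near $[(l-2)\theta,(l+2)\theta]$. Then
$$c_l=f_l(D)c_lf_l(D),\qquad k_1=\sum_{l=1}^K\operatorname{Per}(c_l).$$

Starting from $D_0=D$, define
$$b_l=f_l(D_{l-1})c_lf_l(D_{l-1}),\qquad D_l=D_{l-1}+\operatorname{Per}(b_l).$$
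The projections $1_{I_l+n}(D_{l-1})$, $n\in\mathbb Z$, are mutually orthogonal and reduce both $D_{l-1}$ and $D_l$. On the range of the $n$th projection, $D_l$ has spectrum within $\|b_l\|$ of $I_l+n$. On the complement of all these ranges, the two operators agree. Hence, for small $\|k\|$,
$$\rho(D_{l-1},D_l)\le6\theta+\|b_l\|\le7\theta<\delta.$$
Inductively, each $D_l$ is tame, its flag is connected to $L_D$, $\rho(D,D_l)\le7$, and $\|D-D_l\|=O(\|k\|)$.

Fourier inversion and Duhamel's formula give $\|f_l(D)-f_l(D_{l-1})\|=O(\|k\|)$. Thus $\|b_l-c_l\|=O(\|k\|^2)$. Since $\rho(D,D_{l-1})\le7$, there is an interval $J$ of length $16$ with
$$\pm(b_l-c_l)\le\|b_l-c_l\|\,1_J(D).$$
Summing over translates gives $\|\operatorname{Per}(b_l-c_l)\|\le17\|b_l-c_l\|$. Therefore $D_K=D+k_1+O(\|k\|^2)$. Together with (4.2), this proves the claim.

Now let $\partial+k$ be any connection, and let $n$ be large. Put $D^{(0)}=\partial$ and $W_0=1$. Apply the claim to $D^{(j)}$ and $W_j^*kW_j/n$. Call the result $D^{(j+1)}$, and put $W_{j+1}=W_je^{iy}$. Each $D^{(j)}$ is admissible, and by induction
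$$\|W_j^*(\partial+jk/n)W_j-D^{(j)}\|=O(j\|k\|^2/n^2).$$
Take $j=n$, pass to holonomies, and let $n\to\infty$. ∎

## 5. Exponential models

For $h=h^*\in A$, the connection $\partial+h$ is admissible, because $\rho(\partial+sh,\partial+s'h)\le|s-s'|\,\|h\|$. Its profile is
$$N_{\partial+h}(t)=\sum_{n>-m}[(t-n-h)_+]-me\qquad\text{whenever }t+m>\max\operatorname{sp}(h).\tag{5.1}$$

For a sequence $c_1,\dots,c_{RK}$ in $\mathrm{Cu}(A)$, define its *residue sums* by
$$s_l=\sum_{n=0}^{R-1}c_{l+nK}\qquad(1\le l\le K).$$

**Lemma 5.1.** *Let $N$ be a profile and $b_l=N(-l/K)$. Suppose $e\ge c_1\ge\dots\ge c_{RK}$ and, for some integer $q\ge0$,*
$$b_{l+q}\ll s_l\le b_l\qquad(1\le l\le K).$$
*Then $d(N,N_{\partial+h})\le(q+2)/(2K)$ for some $h=h^*\in A$.*

*Proof.* By shrinking the $c_i$, from the last to the first, we may assume that $c_{i+1}\ll c_i$. By (C3) and (3.1), there are submodules $A\supset G_1\Supset\dots\Supset G_{RK}\Supset G_{RK+1}=0$ with $[G_i]=c_i$. Choose positive contractions $p_i$ that fix $G_{i+1}$ pointwise and satisfy $\overline{p_iA}=G_i$.

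Put $\eta=1/K$ and $h_0=-\eta\sum_ip_i$. Since $p_ip_{i+1}=p_{i+1}$, the element
$$(-(i-1)\eta-h_0)_+=\eta\sum_{j\ge i}p_j$$
has class $c_i$. By (5.1), the element $h_1=h_0-1-\eta$ satisfies $N_{\partial+h_1}(-l\eta)=s_l$ for $1\le l\le K$. Periodicity and monotonicity give
$$N(t-(q+1)\eta)\le N_{\partial+h_1}(t)\le N(t+\eta)\qquad(t\in\mathbb R).$$
Take $h=h_1-q\eta/2$. ∎

It remains to find decreasing sequences with prescribed residue sums. We choose their terms greedily. Each use of (C2) causes an error, but these errors telescope.

**Lemma 5.2.** *Suppose that in $\mathrm{Cu}(A)$*
$$b_K\le\dots\le b_1\le b_K+z,\qquad b_1\le Rz,\qquad b_l'\ll b_l.$$
*Then there is a sequence $z\ge c_1\ge\dots\ge c_{RK}$ whose residue sums satisfy $s_l\le b_l$ and $b_l'\ll s_l+z$.*

*Proof.* Put $c_0=z$. Once $c_1,\dots,c_i$ have been chosen, write
$$s_l=\sum c_j,\qquad\hat s_l=\sum c_{j-1},$$
where both sums run over $1\le j\le i$ with $j\equiv l\pmod K$. Let $m_l$ be the number of indices $j\equiv l$ with $i<j\le RK$. We maintain, for all $l$,
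$$\text{(I)}\quad s_l\ll b_l\wedge\hat s_l,\qquad\qquad\text{(II)}\quad b_l'\ll b_l\wedge(s_l+m_lc_i+z).$$
These hold for $i=0$. For $i=RK$ they give the lemma.

Let the next index be $i+1=p+nK$, with $1\le p\le K$. Choose $s_p\ll\sigma\ll b_p\wedge\hat s_p$. By (C2) there is $w$ with
$$\sigma+w\le b_p\le\hat s_p+w.$$
Here $\hat s_p=\sum_{j=0}^{n-1}c_{p-1+jK}$. There are two cases for $l$.

- If $l<p$, termwise comparison gives $\hat s_p\le s_l$. Also $b_l\le b_p+z$.
- If $l\ge p$, then $c_{p-1}\le z$ and $c_{p-1+jK}\le c_{l+(j-1)K}$ for $1\le j<n$, so $\hat s_p\le s_l+z$. Also $b_l\le b_p$.

In both cases $b_l\le s_l+w+z$.

Put $c=c_i\wedge w$. Expanding $m_lc$ by (C5) gives $m_lc\ge(m_lc_i)\wedge w$. Therefore
$$s_l+m_lc+z\ge(s_l+m_lc_i+z)\wedge b_l.$$
So (II) holds with $c$ in place of $c_i$, and hence with a sufficiently large $c_{i+1}\ll c$. Transferring one copy of $c_{i+1}$ from $m_pc_{i+1}$ to $s_p$ gives (II) at the next stage. Finally,
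$$s_p+c_{i+1}\ll\sigma+c\le b_p\wedge(\hat s_p+c_i),$$
which gives (I) at the next stage. ∎

The sets whose density is asserted in Theorems A and B are invariant under conjugation. By Proposition 4.2, it suffices to approximate $u=\operatorname{hol}(D)$ for admissible $D$.

Subtracting an integer from $D$ preserves admissibility and holonomy. We may therefore assume $L_D(-2)\supset\mathcal H_0$, so that $N_D(t)\in\mathrm{Cu}(A)$ for $t\ge-2$. Fix a large integer $K$ and put
$$b_l=N_D(-l/K).$$
Then $b_{l+1}\ll b_l$ and $b_l=b_{l+K}+e$.

### Proof of Theorem A

Apply Lemma 5.2 with $z=e$, $b_l'=b_{l+1}$ and $R$ large. It gives $b_{l+K+1}\ll s_l\le b_l$. By Lemma 5.1 there is $h$ with
$$d(N_D,N_{\partial+h})\le\frac12+\frac3{2K}.$$
By Proposition 4.1, a unitary path of length less than $\pi+4\pi/K$ joins $u$ to an exponential $e^{ih_1}$. So $u$ is within $5\pi/K$ of a unitary $u'$ that is joined to $e^{ih_1}$ by a path of length $\ell<\pi$.

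Applying that path to unit vectors shows that $\operatorname{Re}(e^{-ih_1}u')\ge\cos\ell>-1$. Hence $e^{-ih_1}u'=e^{ih_2}$ with $\|h_2\|<\pi$. Let $K\to\infty$. ∎

### Proof of Theorem B

If the spectrum of $u$ is not the whole circle, then $u$ is an exponential. Otherwise $A$ is infinite-dimensional, and $\operatorname{sp}(D)=\mathbb R$ because $\operatorname{sp}(D)$ is closed and $\mathbb Z$-periodic. As in [L2], we will put all the winding of the logarithm into a small hereditary subalgebra.

Let $f\ge0$ be a nonzero continuous function with compact support in $(-(l+1)/K,-l/K)$. Then $f(D)$ is a nonzero finite matrix. Its range is orthogonal to $L_D(-(l+1)/K)$ and lies in $L_D(t)$ for some $t<-l/K$. Thus $b_{l+1}+[f(D)]\ll b_l$.

By simplicity, finitely many nonzero Cuntz classes have a nonzero common lower bound. By Glimm's halving lemma, that bound dominates $2z$ for some $z\ne0$. Using periodicity, we obtain $z\ne0$ with
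$$b_{l+1}+2z\ll b_l\qquad\text{for all }l.\tag{5.2}$$
By simplicity, $b_{K+1}\le Rz$ for some $R$. Lemma 2.1 and interpolation give
$$b_{K+2}\le y'\ll y''\ll y\le b_{K+1},\qquad y\le y'+z.$$

For $3\le l\le K$, use (C2) to choose $a_l$ with $y''+a_l\le b_l\le y+a_l$. Then
$$\begin{aligned}
y''+a_3&\le b_3\ll b_2=b_{K+2}+e\le y''+e,\\
y''+z+a_{l+1}&\le b_{l+1}+z\ll b_l\le y''+z+a_l\qquad(3\le l<K),\\
y''+2z&\le b_{K+1}+2z\ll b_K\le y''+z+a_K.
\end{aligned}$$
By (C4), $e\ge a_3\ge\dots\ge a_K\ge z$. Put $a_1=a_2=a_3$.

Apply Lemma 5.2 with a single residue class to $y'\ll y''\le Rz$. It gives $z\ge w_1\ge\dots\ge w_R$ whose sum $w$ satisfies $w\le y''$ and $y'\le w+z$.

Consider the decreasing sequence consisting of $a_1,\dots,a_K$, followed by $K$ copies of $w_1$, then $K$ copies of $w_2$, and so on. Its residue sums are $s_l=a_l+w$. For $l\ge3$ we have $s_l\le b_l$, and by (5.2)
$$b_{l+1}+2z\ll b_l\le y'+z+a_l\le s_l+2z.$$
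So $b_{l+1}\ll s_l$ by (C4). Since $s_1=s_2=s_3$, it follows that $b_{l+3}\ll s_l\le b_l$ for all $1\le l\le K$.

Lemma 5.1 gives $h$ with $d(N_D,N_{\partial+h})\le5/(2K)$. By Proposition 4.1, $u$ is within $6\pi/K$ of an exponential. Let $K\to\infty$. ∎

### Proof of Corollary C

The inequality $d_W\le d_U$ is known [JST, Lemma 2.1]. Suppose $d_W(a,b)<r$. Unitise, and pass to a separable unital subalgebra of stable rank one in which this inequality still holds. The subequivalences defining $d_W$ then hold for all real $t$.

By (5.1), $d(N_{\partial-sa},N_{\partial-sb})\le sr$ for $s>0$. Proposition 4.1 gives a unitary $w_s$ with
$$\|e^{-2\pi isa}-w_se^{-2\pi isb}w_s^*\|\le2\pi sr+s^2.$$
Expanding the exponentials gives $\|a-w_sbw_s^*\|\le r+O(s)$. Let $s\to0$. ∎

## 6. Two exponentials are needed

Let
$$A=\{f\in C([0,1],M_2): f(0)\text{ and }f(1)\text{ are diagonal},\ f_{11}(0)=f_{11}(1)\}.$$
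This algebra has stable rank one: perturb the boundary values to be invertible, then perturb the path off the singular matrices, which have real codimension two.

Let $u(t)=e^{2\pi it}\operatorname{diag}(1,-1)$. Then
$$u(t)=\operatorname{diag}(e^{2\pi it},e^{-2\pi it})\,\exp\bigl(i\operatorname{diag}(0,\pi+4\pi t)\bigr).$$
The first factor is a based loop in the simply connected group $SU(2)$. Hence $u\in U_0(A)$.

Suppose $\|u-e^{ih}\|<1$ for some $h=h^*\in A$. Then $e^{-2\pi it}e^{ih(t)}$ has one eigenvalue in the open right half-plane and one in the open left half-plane. Let $q(t)$ be the spectral projection for the first. It is continuous, commutes with $h(t)$, and equals $e_{11}$ at both endpoints.

The continuous function $\mu(t)=\operatorname{Tr}(q(t)h(t))$ therefore satisfies $\mu(0)=\mu(1)$ and $\cos(\mu(t)-2\pi t)>0$ for all $t$. This contradicts the intermediate value theorem. So single exponentials are not dense in $U_0(A)$.
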